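\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}\newtheorem{remark}{Remark}[section]
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm\itshape}
{\endinnercustomthm}

\title{Modes, quasi-modes and Percival's conjecture\\ for sub-Riemannian and Riemannian Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An accurate quasi-mode locates an eigenvalue, but it need not resemble any eigenfunction. We prove that this difficulty disappears for almost every Laplacian. On any closed sub-Riemannian or Riemannian manifold, for almost every smooth density, every sufficiently accurate quasi-mode has the same limit distribution as a sequence of true eigenfunctions. The proof is an estimate on second differences of sums of eigenvalues, and it uses no information on the dynamics.

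We deduce Percival's conjecture for the Laplacian of any three-dimensional contact metric and almost every density. The eigenfunctions split into a regular family and an irregular family. Each regular eigenfunction concentrates entirely on one KAM torus of the Reeb flow, every such torus occurs, and the proportion of regular eigenfunctions is the Popp measure of the union of the tori. The irregular eigenfunctions are distributed on average over the complement, and they equidistribute there if the flow is ergodic on it.

For the Laplace--Beltrami operator of almost every metric, we obtain the same splitting on the two-sphere and for nearly flat tori of any dimension. We also prove that every non-resonant elliptic closed geodesic carries a quantum limit.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The quantum ergodicity (QE) theorem \cite{Shn,Zel87,CdV85} describes most eigenfunctions of a Laplacian whose classical flow is ergodic. Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT} found its analogue for sub-Riemannian (sR) Laplacians on contact three-manifolds, where the relevant flow is the Reeb flow. Extensions are given in \cite{Sav,Ben}. Ergodicity, however, fails on open sets of systems, because KAM tori fill sets of positive measure. For such \emph{mixed} systems, Percival \cite{Per} predicted that the spectrum splits into two parts (see also \cite{BR}). The eigenfunctions of the regular part should be carried by individual invariant tori, those of the irregular part by the rest of the phase space, and the proportions should be given by the invariant volume.

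For elliptic operators, approximate eigenfunctions of this kind have been known for fifty years. Accurate \emph{quasi-modes} can be attached to elliptic closed geodesics \cite{Ral} and to KAM tori \cite{CdV77,Laz,Pop}. As Arnold stressed \cite{Arn}, a quasi-mode need not look like a mode. It is close to a combination of eigenfunctions whose eigenvalues lie in a very short interval, and there may be many of these, all spread far from the torus. For this reason it has been hard even to show that KAM systems are not QE (see the discussion of Problem~5 in \cite{Zel05}).

The closest earlier results use Hassell's idea \cite{Has} of following eigenvalues along a deformation. For almost every value of the parameter, Gomes proved a form of Percival's conjecture for mushroom billiards \cite{Gom18}, and the failure of QE for KAM Hamiltonians \cite{Gom23}. In dimension two, Gomes and Hassell \cite{GH} proved that almost every KAM torus receives positive mass from some quantum limit. Other results on divided phase spaces are in \cite{MO,Riv13,Gal}; see \cite{Dya} for a survey. As far as we know, neither full concentration on KAM tori nor the predicted proportion of regular eigenfunctions has been established for a general class of KAM systems.

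We obtain both from a general comparison between modes and quasi-modes.

\medskip

Let $(M,D,g)$ be a closed connected sR manifold of dimension at least two. Here $D\subset TM$ is a bracket-generating subbundle, possibly equal to $TM$, and $g$ is a metric on $D$. A smooth positive density $\mu$ determines a Laplacian $\triangle=\triangle_\mu$. We denote by $\lambda_1\leq\lambda_2\leq\cdots$ the eigenvalues of $-\triangle$, by $(\phi_n)$ any orthonormal eigenbasis of $L^2(M,\mu)$, and by $N(\lambda)$ the counting function. We fix $d_0$ such that $N(\lambda)=\mathrm{O}(\lambda^{d_0})$, and we set
$$
p=5d_0+1,\qquad W_\lambda=\mathrm{Span}\{\phi_n \mid |\lambda_n-\lambda|\leq\lambda^{-p}\}.
$$
We call $W_\lambda$ the \emph{window} at $\lambda$. A \emph{quasi-mode of order $p$} is a sequence of unit vectors $u_j$ and of numbers $E_j\to+\infty$ such that $\Vert(\triangle+E_j)u_j\Vert=\mathrm{o}(E_j^{-p})$.

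The words ``almost every'' refer to Lebesgue measure on the coefficients of a smooth perturbation (see Section \ref{sec:ae}). Limits of measures are weak limits.

\begin{customthm}{A}\label{thmA}
For almost every density $\mu$, the following holds.
\begin{enumerate}
\item For every continuous function $f$ on $M$,
$$
\sup\Big\{\Big|\int_M f\,(|u|^2-|v|^2)\,d\mu\Big| \ \Big|\ u,v\in W_\lambda,\ \Vert u\Vert=\Vert v\Vert=1\Big\}\longrightarrow 0
$$
as $\lambda\to+\infty$, the supremum being $0$ when $W_\lambda=\{0\}$.
\item If $(u_j,E_j)$ is a quasi-mode of order $p$, then $W_{E_j}\neq\{0\}$ for large $j$, and
$$
|\phi_{n_j}|^2\mu-|u_j|^2\mu\longrightarrow 0
$$
for every choice of eigenfunctions $\phi_{n_j}\in W_{E_j}$.
\end{enumerate}
\end{customthm}

\begin{remark}
No eigenvalue is discarded, and one set of densities works for all quasi-modes. The theorem does not bound the dimension of $W_\lambda$, and its conclusion can fail for special densities (see Section \ref{sec:ex}). We have not tried to optimize $p$.
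\end{remark}

Suppose now that $\dim M=3$ and that $D$ is an oriented contact distribution. Let $Z$ be the Reeb field and $\nu$ the Popp probability measure; neither depends on $\mu$. A \emph{KAM family} is a compact set formed by a smooth family of invariant tori of $Z$ with Diophantine linear flows (Definition \ref{def:kam}). Each such torus $T$ carries a unique invariant probability measure $\nu_T$.

Our second result is Percival's conjecture in this setting.

\begin{customthm}{B}\label{thmB}
Let $(M,D,g)$ be any closed connected 3D contact sR manifold, with $D$ oriented, and let $\mathcal{R}$ be a countable union of KAM families. For almost every density $\mu$ and for every eigenbasis, the following holds.
\begin{enumerate}
\item For every torus $T$ of these families, a subsequence of $(|\phi_n|^2\mu)$ converges to $\nu_T$.
\item There is a partition $\N^*=R\sqcup I$ into sets of densities $\nu(\mathcal{R})$ and $1-\nu(\mathcal{R})$, and there are KAM tori $T_n\subset\mathcal{R}$ for $n\in R$, such that
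$$
|\phi_n|^2\mu-\nu_{T_n}\longrightarrow0\qquad (n\in R,\ n\to+\infty).
$$
Moreover,
$$
\frac{1}{N(\lambda)}\sum_{n\in R,\ \lambda_n\leq\lambda}|\phi_n|^2\mu\longrightarrow\nu_{|\mathcal{R}},\qquad
\frac{1}{N(\lambda)}\sum_{n\in I,\ \lambda_n\leq\lambda}|\phi_n|^2\mu\longrightarrow\nu_{|M\setminus\mathcal{R}} .
$$
\item If $\nu(\mathcal{R})<1$ and the Reeb flow is ergodic on $M\setminus\mathcal{R}$, then $|\phi_n|^2\mu$ converges to $\nu_{|M\setminus\mathcal{R}}/(1-\nu(\mathcal{R}))$ along a subset of $I$ of density $1-\nu(\mathcal{R})$.
\end{enumerate}
\end{customthm}

\begin{remark}
For $\mathcal{R}=\emptyset$, the third item is the equidistribution statement of \cite[Theorem A]{CHT}. In the other direction, one KAM family of positive measure rules out QE for almost every $\mu$.
\end{remark}

\begin{remark}
Although Theorem \ref{thmB} is stated on $M$, it is a statement in the phase space of the Reeb flow. By \cite[Theorem B]{CHT}, after removing a set of indices of density zero, all quantum limits are carried by the characteristic cone. For a real eigenbasis they are then the even lifts of their projections to $M$.
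\end{remark}

In the Riemannian case, one wants to use the Riemannian volume and to locate the eigenfunctions in $S^\star M$. We therefore vary the metric. Quantum limits (QLs) of real eigenfunctions are invariant under $(x,\xi)\mapsto(x,-\xi)$, so we replace every measure on $S^\star M$ by its \emph{even part}. KAM families of the geodesic flow are defined in Section \ref{sec:riem}.

We call an invariant torus \emph{admissible} in each of the following cases:
\begin{itemize}
\item it is a graph over $M$;
\item $M=\mathbb{S}^2$;
\item $\dim M=2$ and the projection of the torus is not the whole of $M$.
\end{itemize}
An elliptic closed geodesic, with Floquet multipliers $e^{\pm i\theta_1},\dots,e^{\pm i\theta_{d-1}}$, is \emph{non-resonant} if $\pi,\theta_1,\dots,\theta_{d-1}$ are rationally independent.

\begin{customthm}{C}\label{thmC}
Let $M$ be a closed connected manifold of dimension $d\geq2$. For almost every Riemannian metric, every eigenbasis of the Laplace--Beltrami operator has the following properties, up to taking even parts.
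\begin{enumerate}
\item The invariant probability measure of every non-resonant elliptic closed geodesic is a QL.
\item Let $\mathcal{R}=-\mathcal{R}$ be a countable union of KAM families of admissible tori. The three conclusions of Theorem \ref{thmB} hold in $S^\star M$, for the geodesic flow, the Liouville probability measure and the microlocal lifts of the $\phi_n$.
\item If $M=\mathbb{S}^2$, every semi-classical measure of a quasi-mode of order $p$ is a QL. Moreover, let $A=-A$ be an open subset of $S^\star M$ bounded by finitely many KAM tori, and lying on one side of each. Then every QL is supported in $\overline{A}$ or in $S^\star M\setminus A$.
\end{enumerate}
\end{customthm}

\begin{remark}
We do not describe individual irregular eigenfunctions without an ergodicity assumption, apart from the last assertion of Theorem \ref{thmC}. For non-admissible tori, our method identifies only the moments of order two of the QL in the momentum variable.
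\end{remark}

\paragraph{A path from quasi-modes to modes.}
Let $H_s=H+sV$, and let $S_j(s)$ be the sum of the first $j$ eigenvalues of $H_s$. By Ky Fan's principle \cite{Fan}, $S_j$ is concave. Suppose that the window beginning at $\lambda_j(s)$ contains two vectors on which $V$ has different averages. One of them is the better test vector for $H_{s+\sigma}$ and the other for $H_{s-\sigma}$, so $S_j$ has almost a corner at $s$. The total variation of $S_j'$ is polynomial in $j$. Hence this happens only on a set of parameters of small, summable measure. As in \cite{Has}, we use the velocities of eigenvalues, but we need to know nothing about the other eigenfunctions.

Theorem \ref{thmA} then reduces Theorem \ref{thmB} to the construction of enough quasi-modes. We build them on each KAM family and in each Landau level. Their total number matches the Weyl law.

\paragraph{Organization of the paper.}
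Section \ref{sec:prel} fixes the setting and Section \ref{sec:ex} gives examples. Section \ref{sec:window} contains the window estimate and the proof of Theorem \ref{thmA}. Quasi-modes are constructed in Section \ref{sec:qm} and counted in Section \ref{sec:count}, where Theorem \ref{thmB} is proved. Section \ref{sec:riem} treats the Riemannian case.

\section{Geometric and spectral preliminaries}\label{sec:prel}

Throughout, $D_x=-i\partial_x$ and $\T^d=\R^d/2\pi\Z^d$. A smooth object is \emph{flat} on a set if it vanishes there to infinite order.

\subsection{Sub-Riemannian Laplacians}

The operator $-\triangle_\mu$ is associated with the form $\int_M|\nabla\phi|^2d\mu$, where $\nabla$ is the horizontal gradient. It is subelliptic \cite{Hor}. Its resolvent is therefore compact, $N(\lambda)$ grows at most polynomially, and $\triangle_\mu$ maps $C^\infty(M)$ onto the space of smooth functions of zero $\mu$-mean. The form is dominated by that of a Riemannian metric, so the min-max principle gives
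\begin{equation}\label{upper}
\lambda_j\leq Cj^{2/\dim M}\leq Cj .
\end{equation}

If $\mu=e^{2w}\mu_0$, the map $\phi\mapsto u=e^w\phi$ is unitary from $L^2(\mu)$ to $L^2(\mu_0)$. It transforms the form of $1-\triangle_\mu$ into
\begin{equation}\label{form}
q(u)=\int_M\big(|\nabla u-u\nabla w|^2+|u|^2\big)\,d\mu_0 ,
\end{equation}
whose domain does not depend on $w$.

\subsection{Almost every density, almost every metric}\label{sec:ae}

Let $\mu_0$ be any smooth density. Let $(w_k)_{k\geq1}$ be real functions spanning a dense subspace of $C^\infty(M)$, such that $\sum_k\Vert w_k\Vert_{C^r}<\infty$ for every $r$. We set
$$
\mu_t=\exp\Big(2\sum_kt_kw_k\Big)\mu_0,\qquad t\in[-1,1]^{\N^*}.
$$
A property holds for \emph{almost every density} if, for all such data, it holds for almost every $t$ with respect to the product of the normalized Lebesgue measures.

For metrics we use in the same way $g_t=g_0+\sum_kt_kh_k$. The symmetric tensors $h_k$ span a dense subspace, are summable in every $C^r$ norm, and satisfy $\sum_k\sup|h_k|_{g_0}<1/4$.

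In both cases, a property that holds almost everywhere holds on a $C^\infty$-dense set.

\subsection{The Reeb flow and its KAM families}

In the 3D contact case, let $\alpha$ be the contact form such that $d\alpha_{|D}$ is the area form of $g$. The Reeb field is defined by $\alpha(Z)=1$ and $\iota_Zd\alpha=0$. We set $P=|\alpha\wedge d\alpha|$ and $\nu=P/P(M)$.

We use two results of \cite{CHT}, valid for every $\mu$ and without ergodicity. The first is the local Weyl law \cite[Theorem 4.2]{CHT}:
\begin{equation}\label{weyl}
N(\lambda)\sim\frac{P(M)}{32}\lambda^2,\qquad \frac1{N(\lambda)}\sum_{\lambda_n\leq\lambda}|\phi_n|^2\mu\longrightarrow\nu .
\end{equation}
The second is \cite[Lemma 6.2 and Proposition 6.2]{CHT}. If $f$ is smooth and $f_\tau$ is its average along the Reeb flow over $[-\tau,\tau]$, then
\begin{equation}\label{variance}
\frac1{N(\lambda)}\sum_{\lambda_n\leq\lambda}\Big|\int_M(f-f_\tau)|\phi_n|^2d\mu\Big|^2\longrightarrow0 .
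\end{equation}

\begin{definition}\label{def:kam}
Let $\T^2_\theta\times J_s$ be smoothly embedded in $M$, where $J$ is an open interval, and let $K\subset J$ be compact without isolated points. The set $\mathcal{K}=\T^2\times K$ is a \emph{KAM family} if, for $s\in K$, we have $Z=\omega(s)\cdot\partial_\theta$ on $T_s=\T^2\times\{s\}$, with
\begin{equation}\label{dioph}
|\omega(s)\cdot k|\geq\gamma|k|^{-\kappa}\qquad\forall k\in\Z^2\setminus\{0\},
\end{equation}
for some $\gamma,\kappa>0$ independent of $s$.
\end{definition}

No twist condition is required. Small divisors enter only through the following classical lemma, in which $\langle r\rangle$ denotes the mean over $\theta$.

\begin{lemma}\label{lem:cohom}
Let $\omega$ be smooth on $J$ and satisfy \eqref{dioph} on $K$. For every smooth $r(\theta,s)$ there is a smooth $F(\theta,s)$, real if $r$ is real, such that $\omega\cdot\partial_\theta F-r+\langle r\rangle$ is flat on $\T^2\times K$.
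\end{lemma}

\begin{proof}
Let $\psi$ be smooth, even, equal to $1$ near $0$ and supported in $(-\frac12,\frac12)$. Set $\psi_k(s)=\psi(|k|^\kappa\omega(s)\cdot k/\gamma)$ and
$$
F=\sum_{k\neq0}\frac{1-\psi_k(s)}{i\,\omega(s)\cdot k}\,r_k(s)e^{ik\cdot\theta},
$$
where the $r_k$ are the Fourier coefficients of $r$. All derivatives of the multipliers grow polynomially in $k$, so the series converges in $C^\infty$. The error is $-\sum_{k\neq0}\psi_kr_ke^{ik\cdot\theta}$, and each of its terms vanishes near $K$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The flat Heisenberg case}
On the compact Heisenberg quotient of \cite[Section 3.1]{CHT}, with the Haar density, the eigenspace of the eigenvalue $m$ contains functions that concentrate on any prescribed Reeb orbit as $m\to+\infty$. The first conclusion of Theorem \ref{thmA} therefore fails for this density.

\subsection{Magnetic fields}
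Consider the circle bundle associated with a non-vanishing magnetic field $b$ on a surface \cite[Section 3.2]{CHT}. The Reeb flow is integrable, with first integral $b$. Assume that $db\neq0$ almost everywhere and that the ratio of the frequencies has nonzero derivative on almost every torus. Then KAM families cover a set of full measure. By Theorem \ref{thmB}, for almost every density, eigenfunctions of density one concentrate on individual tori. Such densities are in general not invariant under the circle action, so separation of variables is not available.

\subsection{Mixed systems}
KAM theory provides smooth families of Diophantine tori of positive measure \cite{Pos,Laz}. They occur near any elliptic closed Reeb orbit that has nonzero twist and no resonance of order at most four. This is an open condition on the metric, and it is compatible with any contact structure. The same holds for closed geodesics on surfaces, and the tori close to the geodesic are admissible.

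For metrics on $\T^d$ close to a flat one, the KAM tori are graphs, and their Liouville measure tends to $1$ with the distance to the flat metric. By Theorem \ref{thmC}, for almost every such metric, a proportion close to $1$ of the eigenfunctions concentrate on pairs $T\cup(-T)$.

\section{The window estimate and proof of Theorem \ref{thmA}}\label{sec:window}

\subsection{The main estimate}

Let $(q_s)_{|s|\leq2}$ be closed Hermitian forms with a common dense domain in a Hilbert space. We assume that $q_s(u)\geq\Vert u\Vert^2$, that $s\mapsto q_s(u)$ is of class $C^2$, and that the associated operators have compact resolvent. We denote their eigenvalues by $\lambda_j(s)$, and we assume that
\begin{equation}\label{hyp}
|q_s'(u)|+|q_s''(u)|\leq C_0\,q_s(u),\qquad \lambda_j(s)\leq C_0\,j .
\end{equation}
We set $S_j=\lambda_1+\dots+\lambda_j$.

For $j\geq2$ such that $\lambda_{j-1}(s)<\lambda_j(s)$, let $O_j(s)$ be the diameter of the set of values $q_s'(u)$, where $u$ runs over the unit vectors of the spectral subspace of $[\lambda_j(s),\lambda_j(s)+j^{-5}]$. For the other values of $j$, set $O_j(s)=0$.

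\begin{proposition}\label{prop:window}
There are $C_1$ and $C_2$, depending only on $C_0$, such that the continuous functions
$$
G_j(s)=\frac{2S_j(s)-S_j(s+\sigma)-S_j(s-\sigma)}{\sigma}+C_1j^{-3/2},\qquad\sigma=j^{-7/2},
$$
satisfy
$$
0\leq O_j\leq G_j\ \text{ on }[-1,1],\qquad \int_{-1}^1G_j(s)\,ds\leq C_2\,j^{-3/2}.
$$
\end{proposition}

\begin{proof}
Constants below depend only on $C_0$. By \eqref{hyp} and Gronwall's lemma, the forms $q_s$ are uniformly equivalent. Hence
\begin{equation}\label{taylor}
q_{s\pm\sigma}(u)\leq q_s(u)\pm\sigma q_s'(u)+C\sigma^2q_s(u).
\end{equation}
We also have $|q_{s'}(u)-q_s(u)|\leq C|s'-s|\,q_s(u)$. By the min-max principle, $S_j$ is Lipschitz with constant $Cj^2$.

Fix $s\in[-1,1]$, and let $e_1,e_2,\dots$ be an eigenbasis for $q_s$. Let $u_+$ and $u_-$ be unit vectors orthogonal to $e_1,\dots,e_{j-1}$, with $q_s(u_\pm)\leq\lambda_j(s)+j^{-5}$. Ky Fan's principle states that $S_j(s')$ is the minimum of $\sum_{i\leq j}q_{s'}(v_i)$ over orthonormal families $(v_1,\dots,v_j)$. We apply it at $s'=s\pm\sigma$ to the family $(e_1,\dots,e_{j-1},u_\pm)$. By \eqref{taylor},
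$$
S_j(s\pm\sigma)\leq S_j(s)+j^{-5}\pm\sigma\Big(\sum_{i<j}q_s'(e_i)+q_s'(u_\pm)\Big)+C\sigma^2j^2 .
$$
When the two inequalities are added, the sums over $i<j$ cancel:
$$
q_s'(u_-)-q_s'(u_+)\leq\frac{2S_j(s)-S_j(s+\sigma)-S_j(s-\sigma)}{\sigma}+\frac{2j^{-5}}{\sigma}+2C\sigma j^2 .
$$
Since $j^{-5}/\sigma=\sigma j^2=j^{-3/2}$, the right-hand side is $G_j(s)$ with $C_1=2+2C$. Taking $u_\pm=e_j$ gives $G_j\geq0$. If $\lambda_{j-1}(s)<\lambda_j(s)$, any two unit vectors of the spectral subspace defining $O_j(s)$ can be used as $u_\pm$. Thus $O_j\leq G_j$.

Finally, the integral of the second difference reduces to boundary terms:
\begin{multline*}
\int_{-1}^1\big(2S_j(s)-S_j(s+\sigma)-S_j(s-\sigma)\big)ds\\
=\int_{1-\sigma}^1\big(S_j(s)-S_j(s+\sigma)\big)ds+\int_{-1}^{-1+\sigma}\big(S_j(s)-S_j(s-\sigma)\big)ds .
\end{multline*}
By the Lipschitz bound, this is at most $2Cj^2\sigma^2$. Dividing by $\sigma$ concludes the proof.
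\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{sec:proofA}

Let $q_t$ be the form \eqref{form} associated with $\mu_t$. Fix $k$, and regard $q_t$ as a function of $s=t_k\in[-2,2]$. By \eqref{upper} and \eqref{form}, the bounds \eqref{hyp} hold uniformly in the other coordinates. The functions $G_j$ are continuous in $t$. By Proposition \ref{prop:window} and Tonelli's theorem, $\sum_jG_j<\infty$ for almost every $t$. Hence, for almost every $t$, we have $O_j\to0$ for all $k$ simultaneously.

Fix such a $t$ and write $\mu=\mu_t$. If $W_\lambda\neq\{0\}$, let $j$ be the first index such that $\lambda_j\geq\lambda-\lambda^{-p}$. For large $\lambda$ we have $\lambda_{j-1}<\lambda_j$ and $j\leq N(\lambda+1)$, so that $2\lambda^{-p}\leq j^{-5}$. Thus $W_\lambda$ is contained in the subspace defining $O_j$. It follows that
\begin{equation}\label{osc}
\mathrm{diam}\,\{\partial_{t_k}q_t(u)\mid u\in W_\lambda,\ \Vert u\Vert=1\}\longrightarrow0\qquad(\lambda\to+\infty),
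\end{equation}
where $W_\lambda$ has been transported to $L^2(\mu_0)$.

If $u$ corresponds to $\phi\in L^2(\mu)$, then differentiating \eqref{form} gives
\begin{equation}\label{deriv}
\partial_{t_k}q_t(u)=-\int_M\nabla w_k\cdot\nabla|\phi|^2\,d\mu=\int_M(\triangle_\mu w_k)\,|\phi|^2\,d\mu .
\end{equation}
This proves the first assertion for $f=\triangle_\mu w_k$. It is obvious for constants. The $w_k$ span a dense subspace of $C^\infty(M)$, and the range of $\triangle_\mu$ consists of all smooth functions of zero mean. So these functions $f$ span a dense subspace of $C^0(M)$, and the first assertion follows.

Let $\Pi_E$ be the orthogonal projector onto $W_E$. By the spectral theorem,
\begin{equation}\label{proj}
\Vert u-\Pi_Eu\Vert\leq E^p\,\Vert(\triangle+E)u\Vert .
\end{equation}
A quasi-mode of order $p$ is therefore at distance $\mathrm{o}(1)$ from a unit vector of $W_{E_j}$. The second assertion now follows from the first. \qed

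\section{Normal form and quasi-modes}\label{sec:qm}

In this section, $(M,D,g)$ is a 3D contact sR manifold, $\mu$ is any smooth density, and $\mathcal{K}=\T^2\times K$ is a KAM family. Landau levels for this operator are discussed in \cite{CdV24,Ben}, and the effect of a potential on QLs is studied in \cite{AR,Riv23}. We give a direct construction that does not rely on these works.

\subsection{Normal form along a KAM family}

\begin{lemma}\label{lem:nf}
Near $\mathcal{K}$, after a change of coordinates $\theta\mapsto\theta+c(s)$, we have
$$
\alpha=a(s)\cdot d\theta+r,
$$
where $r$ is flat on $\mathcal{K}$ and $\det(a,a')\neq0$.
\end{lemma}

\begin{proof}
Since $K$ has no isolated points, a smooth function that vanishes on $\mathcal{K}$ is flat on $\mathcal{K}$. Extend $\omega$ to $J$ by averaging the $\theta$-components of $Z$. Then $Z-\omega(s)\cdot\partial_\theta$ is flat on $\mathcal{K}$.

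Write $\alpha=A\cdot d\theta+A_0\,ds$. On $\mathcal{K}$, the identity $\mathcal{L}_Z\alpha=0$ reads
$$
\omega\cdot\partial_\theta A=0,\qquad \omega\cdot\partial_\theta A_0+A\cdot\omega'=0 .
$$
The first equation shows that $A$ is constant on each torus $T_s$, $s\in K$. Averaging the second gives $A\cdot\omega'=0$, so $A_0$ is constant on $T_s$ as well. Thus $\alpha=a\cdot d\theta+\langle A_0\rangle ds$ modulo a flat form, where $a=\langle A\rangle$. Since $a\cdot\omega=1$ on $K$, we can solve $a\cdot c'=\langle A_0\rangle$ near $K$, which removes the term in $ds$. The contact condition gives $\det(a,a')\neq0$ near $K$.
\end{proof}

From now on we use only this flatness and \eqref{dioph}. We may therefore replace $K$ by any compact subset. We take $K$ and $J$ so small that $(\rho,s)\mapsto\rho\,a(s)$ is a diffeomorphism from $(0,+\infty)\times J$ onto a sector of angle less than $\pi/2$.

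For $s\in J$, define $\omega(s)$ and $b(s)$ by
$$
\omega\cdot a=1,\quad\omega\cdot a'=0,\qquad b\cdot a=0,\quad b\cdot a'=1 .
$$
On $K$, this $\omega$ is the frequency of $Z$. We have $b'\cdot a=-1$, hence $b''\cdot a+b'\cdot a'=0$. Pairing with $a$ and with $a'$, we obtain
\begin{equation}\label{identity}
b'+(b''\cdot a)\,b=-\omega .
\end{equation}

Modulo flat terms, $D$ is spanned by $\partial_s$ and $b(s)\cdot\partial_\theta$, and $d\alpha$ takes the value $1$ on this pair. Both fields preserve $d\theta\,ds$. We use \eqref{form} with $\mu_0=d\theta\,ds$. Near $\mathcal{K}$, the operator $-\triangle$ is then unitarily equivalent to
\begin{equation}\label{H}
H=\sum_{i,j=1}^2P_iG^{ij}P_j+V,\qquad P_1=D_s,\quad P_2=b(s)\cdot D_\theta,
\end{equation}
modulo a second-order operator whose coefficients are flat on $\mathcal{K}$. Here $V(\theta,s)$ is real and $G(\theta,s)$ is positive definite. Since $d\alpha_{|D}$ is the area form of $g$, we may assume that $\det G=1$.

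\subsection{Construction of the quasi-modes}

Let $\mathcal{M}$ be the set of $m\in\Z^2$, with $|m|$ large, at distance at most $1$ from the cone $\{\rho\,a(s)\mid\rho>0,\ s\in K\}$. For $m\in\mathcal{M}$ we write $m=\rho(m)\,a(s(m))$. Then $\mathrm{dist}(s(m),K)=\mathrm{O}(1/\rho(m))$.

\begin{proposition}\label{prop:qm}
Let $\ell,N\in\N$. For $m\in\mathcal{M}$, there are a real number $E_{m,\ell}$ and a unit vector $u_{m,\ell}$, supported in a prescribed neighborhood of $\mathcal{K}$, with the following properties. Write $\rho=\rho(m)$ and $s_0=s(m)$.
\begin{enumerate}
\item $\Vert(\triangle+E_{m,\ell})u_{m,\ell}\Vert=\mathrm{O}(\rho^{-N})$.
\item $E_{m,\ell}=(2\ell+1)\rho+e_\ell(s_0)+\mathrm{o}(1)$, where $e_\ell$ is smooth.
\item $|u_{m,\ell}|^2\mu-(2\pi)^{-2}d\theta\otimes\delta_{s_0}\to0$.
\item In the gauge \eqref{H}, each $\theta$-derivative of $e^{-im\cdot\theta}u_{m,\ell}$ is bounded in $L^2$ uniformly in $m$.
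\end{enumerate}
\end{proposition}

\begin{proof}
Set $\varepsilon=\rho^{-1/2}$ and $s=s_0+\varepsilon y$. We look for a function of the form $\varepsilon^{-1/2}e^{im\cdot\theta}U(\theta,y)$. We first work with formal series in $\varepsilon$, whose coefficients depend smoothly on the parameter $s_0\in J$.

\smallskip\noindent\emph{First step: expansion of the operator.}
Set $p_1=D_y$ and $p_2=-y$. Set also
$$
B=b(s_0)\cdot D_\theta,\qquad B'=b'(s_0)\cdot D_\theta,\qquad c=\tfrac12\,b''(s_0)\cdot a(s_0).
$$
Acting on $U$, we have $\varepsilon P_1=p_1$ and
$$
\varepsilon P_2=\varepsilon\,b(s_0+\varepsilon y)\cdot\big(\varepsilon^{-2}a(s_0)+D_\theta\big)
=p_2+\varepsilon(cy^2+B)+\varepsilon^2(c_3y^3+yB')+\cdots,
$$
where $c_3$ depends only on $s_0$.

We conjugate by the formally unitary series $\mathcal{T}=\exp(i\varepsilon BD_y)$. It commutes with $D_y$ and $D_\theta$, and $\mathcal{T}y\mathcal{T}^{-1}=y+\varepsilon B$. By \eqref{identity}, we have $2cB+B'=-\omega\cdot D_\theta$. Therefore
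\begin{align*}
\mathcal{T}(\varepsilon P_2)\mathcal{T}^{-1}&=p_2+\varepsilon cy^2+\varepsilon^2\big(p_2\,\omega\cdot D_\theta+c_3y^3\big)+\cdots,\\
\mathcal{T}G(\theta,s_0+\varepsilon y)\mathcal{T}^{-1}&=G+\varepsilon\big(y\,\partial_sG+D_y\,b\cdot\partial_\theta G\big)+\varepsilon^2\big((\partial_sG)B+Q\big)+\cdots,
\end{align*}
where $Q$ contains no $D_\theta$, and all coefficients are evaluated at $s_0$.

Thus $\mathcal{T}(\varepsilon^2H)\mathcal{T}^{-1}=\sum_k\varepsilon^kH_k$. The $H_k$ are formally symmetric differential operators in $(\theta,y)$, with coefficients polynomial in $y$. We have $H_0=\sum p_iG^{ij}p_j$. The operator $H_1$ contains no $D_\theta$ and is odd under $y\mapsto-y$. Modulo terms that contain no $D_\theta$,
\begin{equation}\label{H2}
H_2=\Big(\sum_{i,j}p_i(\partial_sG^{ij})p_j\Big)B+\Big(\sum_jG^{2j}(p_2p_j+p_jp_2)\Big)\,\omega\cdot D_\theta .
\end{equation}

\smallskip\noindent\emph{Second step: the transport operator.}
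Since $\det G=1$, we have
$$
H_0=G^{11}\Big(D_y-\frac{G^{12}}{G^{11}}y\Big)^2+\frac{y^2}{G^{11}} .
$$
A dilation and a quadratic phase, both smooth in $(\theta,s_0)$, conjugate $H_0$ to $D_y^2+y^2$. Let $\eta(\theta,y)$ be the resulting normalized eigenfunction for the eigenvalue $E_0=2\ell+1$. It has a definite parity in $y$. The reduced resolvent $\mathcal{S}$ of $H_0$ at $E_0$ preserves the class of functions that are smooth in $(\theta,s_0)$ with values in the Schwartz space.

For a general positive matrix $G$, this eigenvalue equals $(2\ell+1)\sqrt{\det G}$. Differentiating with respect to $G$ at a point where $\det G=1$ gives
\begin{equation}\label{moments}
\tfrac12\langle(p_ip_j+p_jp_i)\eta,\eta\rangle_y=(\ell+\tfrac12)\,(G^{-1})_{ij} .
\end{equation}
For a function $f(\theta)$, define
$$
Lf=\big\langle(H_2-H_1\mathcal{S}H_1)(f\eta),\eta\big\rangle_y .
$$
By \eqref{moments}, the first bracket in \eqref{H2} has expectation $(\ell+\frac12)\,\mathrm{tr}(G^{-1}\partial_sG)$, which vanishes because $\det G=1$. The second has expectation $2\ell+1$. Hence
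\begin{equation}\label{L}
L=(2\ell+1)\,\omega(s_0)\cdot D_\theta+v(\theta,s_0),
\end{equation}
where $v$ is smooth. It is real because $L$ is symmetric.

\smallskip\noindent\emph{Third step: the formal solution.}
We seek $\sum\varepsilon^kU_k$ and $\sum\varepsilon^kE_k$ such that, for every $k$,
\begin{equation}\label{rec}
(H_0-E_0)U_k=-\sum_{i=1}^k(H_i-E_i)U_{k-i},
\end{equation}
modulo terms that are flat for $s_0\in K$. Write $U_k=f_k\eta+U_k^\per$, with $U_k^\perp$ orthogonal to $\eta$ in $L^2(dy)$, and $U_0^\perp=0$. The part of \eqref{rec} orthogonal to $\eta$ determines $U_k^\perp$ from $U_0,\dots,U_{k-1}$.

It remains to cancel the component along $\eta$. By parity, $\langle H_1(f\eta),\eta\rangle_y=0$ for every $f$. So $E_1=0$, and $f_{k-1}$ does not appear in the condition of order $k$. These conditions read
$$
(L-E_2)f_0=0,\qquad (L-E_2)f_{k-2}=E_kf_0+r_k\quad(k\geq3),
$$
where $r_k$ depends only on $f_0,\dots,f_{k-3}$ and $E_2,\dots,E_{k-1}$.

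We take $E_2=e_\ell(s_0)=\langle v\rangle$. By \eqref{L} and Lemma \ref{lem:cohom}, the first equation has a solution $f_0=e^{i\varphi}$ with $\varphi$ real. Setting $f_{k-2}=f_0F$, the next equations become
$$
(2\ell+1)\,\omega\cdot D_\theta F=E_k+r_k/f_0 .
$$
We choose $E_k=-\langle r_k/f_0\rangle$ and apply Lemma \ref{lem:cohom} again.

\smallskip\noindent\emph{Fourth step: the remainders.}
Let $U$ be the truncation of $\mathcal{T}^{-1}\sum\varepsilon^kU_k$ at a large order $n$, and let $E=\varepsilon^{-2}\sum_{k\leq n}\varepsilon^kE_k$. The function $U$ is bounded in $C^\infty(\T^2)$ with values in the Schwartz space, and $U=e^{i\varphi}\eta+\mathrm{O}(\varepsilon)$ in that space. Let $u_{m,\ell}$ be the normalization of
$$
\chi(s)\,\varepsilon^{-1/2}e^{im\cdot\theta}\,U\big(\theta,(s-s_0)/\varepsilon\big),
$$
where $\chi$ is a cutoff equal to $1$ near $K$.

The Taylor remainders of the coefficients grow polynomially in $y$. They contribute $\mathrm{O}(\varepsilon^{n-1})$ to $(\triangle+E)u_{m,\ell}$. Since $\mathrm{dist}(s_0,K)=\mathrm{O}(\varepsilon^2)$, the flat errors in \eqref{rec} are $\mathrm{O}(\varepsilon^\infty)$. The flat coefficients neglected in \eqref{H} are $\mathrm{O}\big((\varepsilon(1+|y|))^r\big)$ for every $r$. They contribute $\mathrm{O}(\varepsilon^\infty)$, as does the cutoff.

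Since $\triangle$ is self-adjoint, replacing $E$ by $E_{m,\ell}=\mathrm{Re}\,E$ does not increase the error. This proves the first two items for $n$ large. The last two follow from the form of $U$, because $\int|e^{i\varphi}\eta|^2dy=1$ for every $\theta$.
\end{proof}

\subsection{Almost orthogonality and number of quasi-modes}

Fix $\ell_0\in\N$ and $N\geq1$. Let $(u_a,E_a)$ be the family formed by the $u_{m,\ell}$ and their complex conjugates, for $m\in\mathcal{M}$ and $\ell\leq\ell_0$. Since $\triangle$ is real, the conjugates are quasi-modes with the same $E_{m,\ell}$. We give them the label $(-m,\ell)$.

\begin{lemma}\label{lem:gram}
We have $\sum_{a'\neq a}|\langle u_a,u_{a'}\rangle|\to0$ as $E_a\to+\infty$, and
$$
\liminf_{\lambda\to+\infty}\frac{\#\{a\mid E_a\leq\lambda\}}{N(\lambda)}\geq\nu(\mathcal{K})\,\frac8{\pi^2}\sum_{\ell\leq\ell_0}\frac1{(2\ell+1)^2}.
$$
\end{lemma}

\begin{proof}
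Let $a=(m,\ell)$ and $a'=(m+k,\ell')$. Integration by parts in $\theta$ and the fourth item of Proposition \ref{prop:qm} give $|\langle u_a,u_{a'}\rangle|\leq C(1+|k|)^{-3}$. By dominated convergence, it suffices to treat a fixed pair $(k,\ell')\neq(0,\ell)$. By symmetry we may assume $m\in\mathcal{M}$, and then $m+k\in\mathcal{M}$ for large $m$.

If $\ell'\neq\ell$, then $|E_a-E_{a'}|\to\infty$. If $\ell'=\ell$, we use $d\rho=\omega\cdot dm$ to get
$$
E_{a'}-E_a=(2\ell+1)\,\omega(s(m))\cdot k+\mathrm{o}(1),
$$
which stays away from $0$ by \eqref{dioph}. In both cases, $(E_a-E_{a'})\langle u_a,u_{a'}\rangle\to0$ by the first item of Proposition \ref{prop:qm}. Hence $\langle u_a,u_{a'}\rangle\to0$.

Up to a bounded set, the cone over $K$ is covered by the unit squares centered at points of $\mathcal{M}$. Since $P(\mathcal{K})=4\pi^2\int_K|\det(a,a')|\,ds$, it follows that
$$
\#\{m\in\mathcal{M}\mid\rho(m)\leq r\}\geq\frac{r^2}2\int_K|\det(a,a')|\,ds-\mathrm{o}(r^2)=\frac{P(\mathcal{K})}{8\pi^2}\,r^2-\mathrm{o}(r^2).
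$$
We apply this with $r=\lambda/(2\ell+1)-C$, sum over $\ell$, double the result to account for the conjugates, and divide by \eqref{weyl}.
\end{proof}

Since $\sum_{\ell\geq0}(2\ell+1)^{-2}=\pi^2/8$, the lower bound tends to $\nu(\mathcal{K})$ as $\ell_0\to+\infty$.

\section{Counting and proof of Theorem \ref{thmB}}\label{sec:count}

Let $\mu$ satisfy the conclusion of Theorem \ref{thmA}. We set $\beta_n=|\phi_n|^2\mu$, and we fix a distance defining the weak topology on probability measures.

Given a torus $T_s$ of a KAM family, choose $m\in\mathcal{M}$ tending to infinity at distance at most $1$ from the ray through $a(s)$. Then $s(m)\to s$. Proposition \ref{prop:qm} and Theorem \ref{thmA} give eigenfunctions with $\beta_{n_j}\to\nu_{T_s}$. This is the first assertion.

\paragraph{First step: a lower bound on the number of regular eigenfunctions.}
Let $\mathcal{K}$ be a finite union of KAM families. Let $\delta_n$ be the distance from $\beta_n$ to the compact set $\{\nu_T\mid T\subset\mathcal{K}\}$. We claim that, for every $\epsilon>0$, the set $\{n\mid\delta_n\leq\epsilon\}$ has lower density at least $\nu(\mathcal{K})$.

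The tori are minimal sets of the flow, so any two of them are equal or disjoint. Given $\epsilon'>0$, inner regularity provides finitely many disjoint compact subfamilies of $\mathcal{K}$, small enough for Section \ref{sec:qm}, of total measure at least $\nu(\mathcal{K})-\epsilon'$. We collect their quasi-modes, with disjoint supports for different subfamilies, taking $N=p+d_0$ and $\ell_0$ large. After discarding finitely many of them, we have:
\begin{itemize}
\item[(a)] $\sum_{a'\neq a}|\langle u_a,u_{a'}\rangle|\leq1/2$ for every $a$, by Lemma \ref{lem:gram};
\item[(b)] $\sum_a\Vert u_a-\Pi_{E_a}u_a\Vert^2\leq1/4$, by \eqref{proj}, since $\sum_aE_a^{-2d_0}<\infty$;
\item[(c)] $\delta_n\leq\epsilon$ whenever $\phi_n\in W_{E_a}$ for some $a$, by Theorem \ref{thmA} and the third item of Proposition \ref{prop:qm};
\item[(d)] $\#\{a\mid E_a\leq\lambda\}\geq(\nu(\mathcal{K})-2\epsilon')N(\lambda)$ for large $\lambda$, by Lemma \ref{lem:gram}.
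\end{itemize}
For a finitely supported sequence $(c_a)$, (a) and (b) give
$$
\Big\Vert\sum_ac_a\Pi_{E_a}u_a\Big\Vert\geq\Big(\frac1{\sqrt2}-\frac12\Big)\Big(\sum_a|c_a|^2\Big)^{1/2}.
$$
So the vectors $\Pi_{E_a}u_a$ are linearly independent. By (c), those with $E_a\leq\lambda-1$ lie in the span of the $\phi_n$ such that $\lambda_n\leq\lambda$ and $\delta_n\leq\epsilon$. The claim follows from (d), since $N(\lambda-1)\sim N(\lambda)$ and $\epsilon'$ is arbitrary.

Letting $\epsilon$ decrease slowly with $n$, we obtain a set $R(\mathcal{K})$ of lower density at least $\nu(\mathcal{K})$, along which $\delta_n\to0$.

\paragraph{Second step: the exact proportion.}
Let $\beta$ be a limit point of
$$
\frac1{N(\lambda)}\sum_{n\in R(\mathcal{K}),\ \lambda_n\leq\lambda}\beta_n .
$$
It is supported in $\mathcal{K}$, it satisfies $\beta\leq\nu$ by \eqref{weyl}, and its mass is at least $\nu(\mathcal{K})$. Hence $\beta=\nu_{|\mathcal{K}}$, and these averages converge.

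Write $\mathcal{R}$ as an increasing union of such sets $\mathcal{K}_i$. Choose $\Lambda_i\to+\infty$ with $N(\Lambda_{i-1})/N(\Lambda_i)\to0$, so large that beyond $\Lambda_i$ the two following properties hold:
\begin{itemize}
\item the above averages for $\mathcal{K}_{i-1}$ and $\mathcal{K}_i$ are within $1/i$ of their limits;
\item the distances $\delta_n$ relative to $\mathcal{K}_i$ are at most $1/i$ on $R(\mathcal{K}_i)$.
\end{itemize}
We define
$$
R=\bigcup_i\{n\in R(\mathcal{K}_i)\mid\Lambda_i<\lambda_n\leq\Lambda_{i+1}\},\qquad I=\N^*\setminus R .
$$
Along $R$, the measure $\beta_n$ approaches some $\nu_{T_n}$ with $T_n\subset\mathcal{R}$. Since $\nu_{|\mathcal{K}_i}\to\nu_{|\mathcal{R}}$ in total variation, the averages over $R$ converge to $\nu_{|\mathcal{R}}$. Subtracting from \eqref{weyl}, the averages over $I$ converge to $\nu_{|M\setminus\mathcal{R}}$. Taking total masses gives the densities. This proves the second assertion.

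\paragraph{Third step: an ergodic complement.}
Let $f$ be smooth and let $\bar f$ be its mean over $M\setminus\mathcal{R}$. By Jensen's inequality, $|\beta_n(f_\tau)-\bar f|^2\leq\beta_n(|f_\tau-\bar f|^2)$. Together with \eqref{variance} and the second step, this gives
$$
\limsup_{\lambda\to+\infty}\frac1{N(\lambda)}\sum_{n\in I,\ \lambda_n\leq\lambda}|\beta_n(f)-\bar f|^2\leq2\int_{M\setminus\mathcal{R}}|f_\tau-\bar f|^2\,d\nu .
$$
By the mean ergodic theorem, the right-hand side tends to $0$ as $\tau\to+\infty$. The usual diagonal extraction, over a countable dense set of functions $f$, proves the third assertion. \qed

\section{The Riemannian case and proof of Theorem \ref{thmC}}\label{sec:riem}

In this section, $\triangle$ is the Laplace--Beltrami operator. If $\Vert u_j\Vert=1$ and $\Vert(\triangle+E_j)u_j\Vert=\mathrm{o}(1)$, the semi-classical measures of $(u_j)$ at scale $h=E_j^{-1/2}$ are probability measures on $S^\star M$ invariant under the geodesic flow.

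We say that two measures on $S^\star M$ have the \emph{same quadratic moments} if they give the same integral to $B_x(\xi,\xi)$ for every continuous symmetric tensor $B$. Taking $B=fg^\star$, we see that they then have the same projection to $M$.

\subsection{Windows for almost every metric}

\begin{proposition}\label{prop:riem}
For almost every metric, the following holds. Let $(u_j,E_j)$ be a quasi-mode of order $p$ with semi-classical measure $\beta$. Then $W_{E_j}\neq\{0\}$ for large $j$, and every QL of a sequence $\phi_{n_j}\in W_{E_j}$ has the same quadratic moments as $\beta$.
\end{proposition}

\begin{proof}
Write the volume of $g_t$ as $e^{2w_t}\mu_0$, and let $q_t$ be the form \eqref{form} for the metric $g_t$ and the function $w_t$. The bounds \eqref{hyp} hold in each variable $t_k$, uniformly in the others. So \eqref{osc} holds for almost every $t$, exactly as in Section \ref{sec:proofA}. Instead of \eqref{deriv}, we now have
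$$
\partial_{t_k}q_t(u)=\int_MB_k(d\phi,d\bar\phi)\,d\mathrm{vol}+\int_M(\triangle\partial_{t_k}w_t)\,|\phi|^2\,d\mathrm{vol},
\qquad B_k=-g_t^{-1}h_kg_t^{-1}.
$$
The second integral is bounded. Hence, for $B=B_k$, the diameter of the set of values of $\lambda^{-1}\int_MB(d\phi,d\bar\phi)\,d\mathrm{vol}$ on the unit sphere of $W_\lambda$ tends to $0$. These values are at most $2\sup|B|$, and the $B_k$ span a dense subspace. So the same holds for every continuous $B$.

For unit vectors of $W_\lambda$, these quantities converge to the quadratic moments of the semi-classical measure. By \eqref{proj}, the normalized vectors $\Pi_{E_j}u_j$ have semi-classical measure $\beta$, and the result follows.
\end{proof}

\subsection{Measures determined by their quadratic moments}

\begin{lemma}\label{lem:unique}
Let $\beta$ and $\beta'$ be invariant probability measures on $S^\star M$ with the same quadratic moments. They have the same even part in each of the following cases.
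\begin{enumerate}
\item Over almost every point $x$ of the base, $\beta$ is carried by a pair $\pm\xi(x)$.
\item $M=\mathbb{S}^2$.
\item $\dim M=2$, and the projection of $\beta$ vanishes on a nonempty open set.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case, disintegrate both measures over their common projection. For almost every $x$, we have $\int\xi\otimes\xi\,d\beta'_x=\xi(x)\otimes\xi(x)$. This tensor has rank one, so $\beta'_x$ is carried by $\pm\xi(x)$.

In the other cases, we may assume that $M$ is oriented, by passing to a double cover. Let $\zeta$ be the difference of the even parts, and let $\zeta=\sum_k\zeta_k$ be its Fourier expansion along the fibers. The odd modes vanish, $\zeta_0=0$, and $\zeta_{-k}=\overline{\zeta_k}$.

We use the decomposition of Guillemin and Kazhdan \cite{GK}. The geodesic field is a sum $\eta_++\eta_-$, where $\eta_\pm$ shifts the mode by $\pm1$. For $k\geq1$, the distributions of mode $k$ annihilated by $\eta_-$ are the holomorphic differentials of degree $k$. Invariance of $\zeta$ gives
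$$
\eta_+\zeta_k+\eta_-\zeta_{k+2}=0 .
$$
Thus, if $k\geq0$ and $\zeta_k=0$, then $\zeta_{k+2}$ is a holomorphic differential. On the sphere it must vanish. In the third case it vanishes over an open set, where neither measure has any mass, and hence everywhere. By induction, $\zeta=0$.
\end{proof}

The first case covers closed geodesics and graphs. The lemma therefore applies to $\nu_T$ for every admissible torus $T$.

\subsection{KAM families of the geodesic flow}

Let $\Gamma\subset\R^d\setminus\{0\}$ be an open cone, and let $\Gamma_0\subset\Gamma$ be a cone with compact base. Let $\Phi$ be a homogeneous symplectic embedding of $\T^d_\theta\times\Gamma_J$ into $T^\star M\setminus0$. Assume that there is a function $p_0(J)$, homogeneous of degree $1$, such that:
\begin{itemize}
\item $|\xi|\circ\Phi-p_0$ is flat on $\T^d\times\Gamma_0$;
\item $\nabla p_0$ satisfies \eqref{dioph} on $\Gamma_0$, for $k\in\Z^d\setminus\{0\}$.
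\end{itemize}
We then call $\mathcal{K}=\Phi(\T^d\times\Gamma_0)\cap S^\star M$ a \emph{KAM family}.

We use the quantum Birkhoff normal form along such a family \cite{CdV77} (see also \cite{Pop}). It is obtained by quantizing $\Phi$ and applying Lemma \ref{lem:cohom} at each order. There is $\vartheta\in\R^d$, accounting for the Maslov class, and there is a Fourier integral operator $U$ associated with $\Phi$, acting on the span of the functions $e_m=(2\pi)^{-d/2}e^{i(m+\vartheta)\cdot\theta}$, $m\in\Z^d$. Microlocally near $\T^d\times\Gamma_0$, it is unitary and
\begin{equation}\label{qbnf}
U^{-1}\sqrt{-\triangle}\,U=F(D_\theta)+R_\infty .
\end{equation}
Here $F$ is a real classical symbol with principal part $p_0$, and the full symbol of $R_\infty$ is flat on $\T^d\times\Gamma_0$.

Consider the indices $m$ such that $\mathrm{dist}(m+\vartheta,\Gamma_0)\leq\sqrt d$. By \eqref{qbnf}, the functions $Ue_m$ are quasi-modes of every order, with $E_m=F(m+\vartheta)^2$. They are orthonormal up to rapidly decaying errors, and their semi-classical measures are the $\nu_T$ with $T\subset\mathcal{K}$. Quasi-modes of disjoint families are orthogonal up to rapidly decaying errors. As in Lemma \ref{lem:gram},
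$$
\#\{m\mid E_m\leq\lambda\}\geq\mathrm{vol}\big(\Gamma_0\cap\{p_0^2\leq\lambda\}\big)-\mathrm{o}(\lambda^{d/2})=(\nu(\mathcal{K})-\mathrm{o}(1))\,N(\lambda),
$$
where $\nu$ is now the Liouville probability measure.

\subsection{End of the proof}

We fix a metric satisfying Proposition \ref{prop:riem}.

\paragraph{Elliptic geodesics.}
By Ralston's theorem \cite{Ral}, a non-resonant elliptic closed geodesic carries quasi-modes of any prescribed order, whose semi-classical measure is the invariant measure of the orbit. Proposition \ref{prop:riem} and Lemma \ref{lem:unique} give the first assertion.

\paragraph{Percival's splitting.}
Let $\beta_n$ be the even part of the microlocal lift of $\phi_n$ to $S^\star M$, defined with a positive quantization. We replace each $\nu_T$ by its even part, and we exhaust $\mathcal{R}$ by finite unions of KAM families such that $\mathcal{K}=-\mathcal{K}$.

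We then follow Section \ref{sec:count}. The quasi-modes $Ue_m$ satisfy (a), (b) and (d). Property (c) follows by compactness from Proposition \ref{prop:riem} and Lemma \ref{lem:unique}, because the tori are admissible. The analogue of \eqref{weyl} is the microlocal Weyl law. The analogue of \eqref{variance} follows from Egorov's theorem, and $f_\tau$ is even whenever $f$ is even. The three steps thus apply unchanged, which gives the second assertion.

\paragraph{The sphere.}
The statement on quasi-modes follows from Proposition \ref{prop:riem} and the second case of Lemma \ref{lem:unique}.

Now let $A$ be as in the theorem, and let $(\phi_{n_j})$ have a QL $\beta$. Set $h=\lambda_{n_j}^{-1/2}$. Near each torus of $\partial A$, choose a function $s(J)$, homogeneous of degree $0$ and with nonzero differential, such that the torus is $\{s=0\}$ and $A$ is $\{s>0\}$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,+\infty)$.

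We define a bounded operator $Q_h$ by the following microlocal prescriptions at frequencies of order $1/h$:
\begin{itemize}
\item near each torus of $\partial A$, it is $U\chi\big(h^{-1/4}s(D_\theta)\big)U^{-1}$;
\item on the rest of $A$ it is the identity, and on the rest of the complement it is zero.
\end{itemize}
They agree on overlaps for small $h$.

The operator $\chi(h^{-1/4}s(D_\theta))$ commutes with $F(D_\theta)$. Its commutator with $R_\infty$ is microlocalized in $\{|s|\leq h^{1/4}\}$, where the symbol of $R_\infty$ and all its derivatives are $\mathrm{O}(h^\infty)$. The calculus of symbols losing $h^{-1/4}$ per derivative then gives
$$
\Vert[\triangle,Q_h]\phi_{n_j}\Vert=\mathrm{O}(h^\infty).
$$
Along a subsequence, one of the two vectors $Q_h\phi_{n_j}$ and $(1-Q_h)\phi_{n_j}$ has norm at least $1/2$. After normalization, it is a quasi-mode of order $p$ with $E_j=\lambda_{n_j}$. Its semi-classical measures are supported in $\overline A$ in the first case, and in $S^\star M\setminus A$ in the second. Since $\phi_{n_j}\in W_{E_j}$, they have the same even part as $\beta$. As $A=-A$, the theorem follows. \qed

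\end{document}
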